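\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\let\emptyset\varnothing
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\col}{\operatorname{col}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}

\title{Hitting all maximal independent sets:\\
the Erd\H{o}s--Gallai--Tuza bound is nearly sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
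\maketitle

\begin{abstract}
Let $\tau(G)$ be the least number of vertices needed to meet every maximal independent set of an $n$-vertex graph $G$. In 1992, Erd\H{o}s, Gallai, and Tuza showed that $\tau(G)$ is at most about $n-\sqrt{kn}$ if all these sets have size at least $k$, and they asked how large $k$ must be to force $\tau(G)<(1-\epsilon)n$. We show that their bound is nearly sharp for every $k$, by constructing such graphs with $\tau(G)\ge n-O(\sqrt{kn}\log^5(2n/k))$. The loss depends only on $n/k$. Hence the threshold in their question is $\epsilon^2n$, up to a factor polylogarithmic in $1/\epsilon$. For $k=cn$, Bollob\'as, Erd\H{o}s, and Tuza conjectured that $\tau(G)=o(n)$. The true maximum is $(1-c^{1/2+o(1)})n$ as $c\to0$, and the conjecture fails even for $3$-colorable graphs. We also determine the maximum of $\tau(G)$ up to a factor $O(\log^3n)$ when $k$ is close to $n$.
\end{abstract}

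\section{Introduction}
\subsection{Background}

Graphs in this paper are finite and simple, and MIS abbreviates (inclusion-wise) maximal independent set.

\begin{definition}
A \textit{transversal} of $G$ is a set of vertices meeting every MIS. Let $\tau(G)$ be the minimum size of a transversal and $i(G)$ the minimum size of an MIS. Put
\[
\tau(n,k)=\max\{\tau(G): |V(G)|=n,\ i(G)\ge k\}.
\]
Following Cooper and Hollars \cite{CH}, an $n$-vertex graph with $i(G)\ge cn$ is called \textit{$c$-hollow}.
\end{definition}

Large sets should be easy to hit. Erd\H{o}s, Gallai, and Tuza \cite{EGT}, working with maximal cliques in the complement, asked how far this is true.

\begin{question}[Erd\H{o}s, Gallai, Tuza 1992]\label{q-egt}
Let $k_\epsilon(n)$ be the least $k$ for which $\tau(n,k)<(1-\epsilon)n$. How large is $k_\epsilon(n)$?
\end{question}

\begin{conjecture}[Bollob\'as, Erd\H{o}s, Tuza; see \cite{Erdos}]\label{conj-bet}
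For fixed $0<c<1$, all $c$-hollow graphs on $n$ vertices satisfy $\tau(G)=o(n)$.
\end{conjecture}

Together these form Problem 611 in Bloom's list of Erd\H{o}s problems \cite{Bloom}. It is shown in \cite{EGT} that $k_\epsilon(n)\ge n^{\Omega(1/\log\log n)}$, and that $\tau(n,k)$ is at most about $n-\sqrt{kn}$. The second bound has a short proof, which we give in the form we need.

\begin{remark}\label{rem-egt}
Call a set of vertices \textit{free} if it contains no MIS. The largest free set has size $\varphi=n-\tau(G)$. The vertices distinct from and nonadjacent to a given vertex form a free set. So $\overline G$ has maximum degree at most $\varphi$, and $V(G)$ splits into $\varphi+1$ cliques. If $i(G)\ge k$, the union of the $k-1$ largest of these cliques is free. Thus
\begin{equation}\label{eq-egt}
\varphi(\varphi+1)\ge(k-1)n .
\end{equation}
\end{remark}

For $k=2$, complements of Kim's triangle-free graphs \cite{Kim} show that the resulting bound on $\varphi$ is sharp up to a factor $O(\sqrt{\log n})$; this case is studied further in \cite{JMRS}. For $k=cn$, Conjecture~\ref{conj-bet} predicts that it is very far from sharp. In that range, Cooper and Hollars \cite{CH} recently constructed $c$-hollow graphs with $\tau(G)=\Omega(n^{1/3}/\log n)$. A companion conjecture about \textit{maximum} independent sets is studied in \cite{Alon,BCY}; we do not address it.

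\subsection{Results and organization}

We prove that \eqref{eq-egt} is close to the truth for all $k$. In the statements below, $C$ denotes a sufficiently large absolute constant.

\begin{theorem}\label{thm-main}
For all integers $2\le k\le n$,
\[
\sqrt{(k-1)n}-\tfrac12\ \le\ n-\tau(n,k)\ \le\ C\sqrt{kn}\,\log^5(2n/k).
\]
\end{theorem}

The logarithm is of $n/k$ rather than $n$, so the theorem keeps its force when $k$ is linear in $n$. This answers Question~\ref{q-egt} up to a factor polylogarithmic in $1/\epsilon$.

\begin{corollary}\label{cor-main}
\begin{enumerate}
\item[(a)] For $0<\epsilon\le\frac12$ and $n$ sufficiently large,
\[
\frac{\epsilon^2n}{C\log^{10}(1/\epsilon)}\le k_\epsilon(n)\le\epsilon^2n+3 .
\]
\item[(b)] Fix $0<c<1$. Every $c$-hollow graph has $\tau(G)\le(1-\sqrt c+o(1))n$, and for each $n\ge2/c$ there is one with $\tau(G)\ge\big(1-C\sqrt c\log^5(2/c)\big)n$.
\end{enumerate}
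\end{corollary}

So for small $c$, a transversal of a $c$-hollow graph may need almost all of the vertices. In particular, Conjecture~\ref{conj-bet} and the ``strong conjecture'' of \cite{CH} are false. It also follows that the maximum of $\tau(G)i(G)/n$ over $n$-vertex graphs, asked for in \cite{CH}, is $\Theta(n)$.

If $G$ is $c$-hollow and $\tau(G)\ge(1-\epsilon)n$, then removing disjoint MIS's one at a time covers all but $\epsilon n$ vertices by at most $1/c$ independent sets. The graphs we seek must therefore be close to having bounded chromatic number. We build them from the following ones.

\begin{theorem}\label{thm-three}
There is a constant $0<\eta<1$ such that, for every integer $M\ge1$, some $3$-partite graph $Q$ with three parts of size $M$ has $i(Q)\ge\eta M$ and $\tau(Q)\ge\eta M+1$.
\end{theorem}

Finally, we treat the other end of the range, where $k$ is close to $n$.

\begin{theorem}\label{thm-large}
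For $n\ge2$ and $n/2\le k\le n$,
\[
\frac{(n-k)^2}{Cn\log^3n}\le\tau(n,k)\le1+\frac{(n-k)^2}{k}.
\]
\end{theorem}

Several ingredients come from earlier work. Cooper and Hollars \cite{CH} also obtain hollowness from a large independent set that the rest of the graph cannot dominate. Section~\ref{sec-three} adapts the induced matching construction of Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld, and Samorodnitsky \cite{FLNRRS}. Section~\ref{sec-main} places random blow-ups on the lines of a finite geometry, a method developed for the Erd\H{o}s--Rogers problem in \cite{DR,Wolfovitz,DRR}; see \cite{MSV} for recent work on that problem. There the cliques have bounded size, and small maximal cliques do no harm.

Section~\ref{sec-prelim} fixes notation. Section~\ref{sec-selectors} constructs two auxiliary graphs, which are combined in Section~\ref{sec-three} to prove Theorem~\ref{thm-three}. Theorem~\ref{thm-main} and its corollary are proved in Section~\ref{sec-main}, and Theorem~\ref{thm-large} in Section~\ref{sec-large}. Section~\ref{sec-questions} lists some questions. Two calculations are deferred to the Appendix.

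\section{Preliminaries}\label{sec-prelim}

We write $[m]=\{1,\dots,m\}$, and $\log$ is the natural logarithm. We use the Chernoff and Hoeffding bounds in their standard forms \cite{AS}, and ``whp'' means with probability tending to $1$. A set $J$ \textit{dominates} $T$ if every vertex of $T$ has a neighbor in $J$.

\begin{observation}\label{obs-dom}
If an independent set $J$ dominates $T$, then $T$ is not a transversal, since any MIS containing $J$ misses $T$.
\end{observation}

\begin{observation}\label{obs-twins}
Replacing a vertex by several nonadjacent copies preserves $\tau$ and does not decrease $i$. Suppose instead that each vertex is replaced by a nonempty clique of at most $B$ copies. An MIS of the new graph is obtained by choosing one copy of each vertex of an old MIS. So $i$ is preserved, and the size of the largest free set grows by a factor of at most $B$.
\end{observation}

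\begin{definition}
A random subset $T$ of a finite set $U$ is \textit{$\epsilon$-spread} if $\pr[A\subseteq T]\le\epsilon^{|A|}$ for every $A\subseteq U$.
\end{definition}

For example, partition $U$ into pieces, take a set of density at most $\epsilon$ in each piece, and permute the pieces independently and uniformly at random. The image is $\epsilon$-spread. For any $\epsilon$-spread $T$, a union bound over sets of size $\lceil x\rceil$ gives
\begin{equation}\label{eq-tail}
\pr[|T|\ge x]\le e^{-x}\qquad\text{for }x\ge e^2\epsilon|U|.
\end{equation}

When the vertices $u$ of a graph carry sets $K(u)$, we write $K(A)=\bigcup_{u\in A}K(u)$. We fix
\[
\delta=1/2000,\qquad\gamma=10^{-5}\delta^2 .
\]

\section{Two selector constructions}\label{sec-selectors}

The graphs in this section have MIS's that can point to a prescribed small set of ``sites'' while avoiding a forbidden set $T$, although no independent set points to many sites.

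\begin{definition}
A \textit{selector} on a set $X$ of \textit{sites} is a graph $F$ with a set $K(u)\subseteq X$ for each vertex $u$, such that
\[
|K(A)\cap K(B)|\le\delta|X|
\]
whenever $A,B\subseteq V(F)$ and no edge joins a vertex of $A$ to a vertex of $B$. (The sets $A$ and $B$ may overlap.)

The selector \textit{handles} $T\subseteq V(F)$ if there is $W\subseteq X$ with $|W|\le\gamma|X|$ such that, for every $Y$ with $W\subseteq Y\subseteq X$ and $|Y|\le20\gamma|X|$, some MIS $J$ of $F$ has $J\cap T=\emptyset$ and $K(J)=Y$.
\end{definition}

Our first selector can have size linear in $|X|$ and handles most small sets. The second has exponential size and handles all small sets.

\subsection{The tree selector}

For $0\le i\le L$, split $[2^L]$ into $m_i=2^{L-i}$ intervals of length $2^i$, the \textit{nodes} of level $i$. The nodes form a binary tree under inclusion. Fix integers $r,s_i\ge1$ and $0\le\lambda_i\le m_i$. If $\lambda_i\ge1$, give each node of level $i$ a list of $r$ \textit{labels} from $[\lambda_i]$, repetitions allowed. We say level $i$ \textit{serves} a number $a$ if any set of at most $a$ of its nodes can be given distinct labels from their lists. This is vacuous for $a<1$.

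The \textit{tree graph} $F$ has a clique $R_v$ for each node $v$. If $v$ has level $i$, then $R_v$ consists of $r+1$ \textit{classes} of $s_i$ vertices. One class is \textit{idle}, and the other $r$ carry the labels in the list of $v$. If $\lambda_i=0$, all $r+1$ classes are idle. An idle vertex has $K(u)=\emptyset$. A labeled vertex $u\in R_v$ has $K(u)=v$. It is joined to all of $R_{v'}$ for every node $v'\subsetneq v$, and to all other vertices with the same level and label.

\begin{lemma}\label{lem-treegraph}
\begin{enumerate}
\item[(a)] If no edge joins $A$ to $B$, then $|K(A)\cap K(B)|\le\sum_i\lambda_i2^i$.
\item[(b)] Given $T\subseteq V(F)$, call a node \emph{blocked} if one of its classes lies in $T$. Suppose the root is not blocked. Let $W$ be the union of the parents of the blocked nodes, and let $W\subseteq Y\subseteq[2^L]$. Suppose level $0$ serves $|Y\setminus W|$, and each level $i\ge1$ serves the number of blocked nodes of level $i-1$. Then some MIS $J$ has $J\cap T=\emptyset$ and $K(J)=Y$.
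\end{enumerate}
\end{lemma}

\begin{proof}
(a) Two vertices whose sets $K$ intersect belong to nested nodes, so they are equal or adjacent. Hence $K(A)\cap K(B)=K(A\cap B)$. The set $A\cap B$ is independent, so it has at most $\lambda_i$ labeled vertices of level $i$.

(b) Choose the inclusion-maximal parents of blocked nodes, together with the singletons in $Y\setminus W$. The chosen nodes partition $Y$, and every blocked node lies strictly inside one of them. Give the chosen nodes of each level distinct labels, and take from each a vertex outside $T$ with its label. From every node not contained in a chosen node, take an idle vertex outside $T$. The resulting set $J$ is independent and $K(J)=Y$. It is maximal because each clique $R_v$ either meets $J$ or is dominated by the vertex taken from a chosen ancestor of $v$.
\end{proof}

\begin{lemma}\label{lem-tree}
There is a constant $\epsilon_0>0$ such that, for all sufficiently large $m$ and all $N\ge m$, some selector $F$ on $m$ sites with $N\le|V(F)|\le24N$ handles any $\epsilon_0$-spread random set with probability at least $1-\exp(-N/\log^7m)$.
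\end{lemma}

\begin{proof}
Take the tree graph with $m\le2^L<2m$, $r=3$, and
\[
\lambda_i=\left\lfloor\frac{\delta m_i}{4(i+1)^2}\right\rfloor,\qquad
s_i=\left\lceil\frac{N}{m_i(i+1)^2}\right\rceil .
\]
It has $4\sum_is_im_i\in[N,24N]$ vertices, and $\sum_i\lambda_i2^i\le\delta m$. Intersecting each $K(u)$ with $[m]$ therefore gives a selector on $[m]$. By Appendix Fact~\ref{fact-hall}(i), we may choose the lists so that level $i$ serves $64\gamma m_i/(i+1)^4$. Indeed, this number is at most $\lambda_i^2/(20m_i)$ if $\lambda_i\ge1$, and it is less than $1$ otherwise.

Put $b_i=\gamma m_i/(8(i+1)^4)$, and suppose $T$ blocks at most $b_i$ nodes of level $i$ for every $i$. Then the root is not blocked, $|W|\le\sum_ib_i2^{i+1}\le\gamma m$, and $b_{i-1}\le4\gamma m_i/(i+1)^4$. Applying Lemma~\ref{lem-treegraph}(b) to $Y\cup W$ shows that $F$ handles $T$, with witness $W\cap[m]$.

Now let $T$ be $\epsilon_0$-spread, and put $b=\lfloor b_i\rfloor+1$. The probability that at least $b$ nodes of level $i$ are blocked is at most
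\[
\binom{m_i}{b}(4\epsilon_0^{s_i})^b\le\left(\frac{32e(i+1)^4}{\gamma}\,\epsilon_0^{s_i}\right)^b .
\]
Since $s_i\ge\max\{1,2^{i-1}/(i+1)^2\}$, a small constant $\epsilon_0$ makes the last base at most $e^{-s_i}$ for all $i$. The probability is then at most $e^{-s_ib_i}\le\exp(-\gamma N/(8(L+1)^6))$. Summing over the $L+1=O(\log m)$ levels finishes the proof.
\end{proof}

\subsection{The cube selector}

\begin{lemma}\label{lem-cube}
There are constants $q$ and $\epsilon_1>0$ such that, for all sufficiently large $m$ and all $N\ge mq^m$, some selector $F$ on $m$ sites with $N\le|V(F)|\le24N$ handles every set of at most $\epsilon_1N$ vertices.
\end{lemma}

\begin{proof}
Put $q=4/\gamma$, an integer, and $\epsilon_1=\gamma/(6q^3)$. Let $\|\cdot\|$ denote cyclic distance from $0$ in $\Z_q$. Call $u\in\Z_q^m$ \textit{typical} if at most $10m/q$ coordinates $x$ have $\|u_x\|\le2$. A $1-o(1)$ proportion of vectors are typical.

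For each typical $u$ and each \textit{label} $z\in[m]$, take $\lceil2N/(mq^m)\rceil$ vertices named $(u,z)$, and set $K(u,z)=\{x:u_x=0\}$. There are between $N$ and $3N$ vertices. A coordinate $x$ is \textit{far} for $u,u'$ if $\|u_x-u'_x\|\ge2$. Two distinct vertices $(u,z)$ and $(u',z')$ are \emph{nonadjacent} exactly when all of the following hold.
\begin{enumerate}
\item[(C1)] $z\ne z'$, $u_{z'}\ne0$, and $u'_z\ne0$.
\item[(C2)] At each far coordinate one of $u,u'$ vanishes, and neither vanishes at two far coordinates.
\item[(C3)] If $u$ vanishes at a far coordinate $x$ and $u'$ vanishes at a far coordinate $x'$, then $z'-z$ has the same sign as $x'-x$, and $|z'-z|\ge2/\delta$.
\end{enumerate}

\textit{$F$ is a selector.} Let $A,B$ be nonempty sets joined by no edge, and fix one vertex in each. Let $Z$ be the set of coordinates at which one of these two vectors is within $2$ of zero, so $|Z|\le5\gamma m$. Compare any $(u,z)$ in one of $A,B$ with the fixed vertex of the other. Every $x\notin Z$ with $\|u_x\|\le1$ is far, so by (C2) there is at most one such $x$.

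Let $x_1<\dots<x_t$ be the elements of $(K(A)\cap K(B))\setminus Z$. Choose vertices $(u^i,z_i)$ with $u^i_{x_i}=0$, alternately from $A$ and from $B$. By the last paragraph, both $x_i$ and $x_{i+1}$ are far for $u^i,u^{i+1}$. So (C3) gives $z_{i+1}\ge z_i+2/\delta$. Hence $|K(A)\cap K(B)|\le5\gamma m+\delta m/2+1\le\delta m$.

\textit{$F$ handles small sets.} Let $|T|\le\epsilon_1N$. Let $T_z$ be the set of vectors $u$ that are not typical or for which all vertices named $(u,z)$ lie in $T$. The average density of the sets $T_z$ in $\Z_q^m$ is at most $\epsilon_1/2+o(1)\le\epsilon_1$.

For $a\in\Z_q^m$, let $B_0(a)=a+\{0,1\}^m$. For $x\in[m]$, obtain $B_x(a)$ from $B_0(a)$ by resetting coordinate $x$ of every vector to $0$. Call $z$ \textit{bad} if $T_z$ contains one of $B_0(a),\dots,B_m(a)$, and put
\[
W=\{z\in[m]:z\text{ is bad}\}\cup\{x\in[m]:a_x\in\{-1,0\}\}.
\]
By Appendix Fact~\ref{fact-fourier}, a uniformly random $a$ has $\E|W|\le(3q^3\epsilon_1+2/q)m=\gamma m$. Fix $a$ with $|W|\le\gamma m$.

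Let $Y\supseteq W$ with $|Y|\le20\gamma m$. Going through $[m]\setminus Y$ in increasing order, assign every $(2/\delta)$-th label to the next element of $Y$, until $Y$ is exhausted. There is room for this by the choice of $\gamma$. For each $z\notin Y$, pick a vertex $(u,z)\notin T$, with $u\in B_x(a)$ if $z$ is assigned to $x$, and with $u\in B_0(a)$ if $z$ is unassigned. Call the resulting set $J$.

Apart from its reset coordinate, a chosen vector can vanish only in $W$. Thus $K(J)=Y$, and (C1) holds within $J$. Two chosen vectors can be far only at their reset coordinates, so (C2) and (C3) hold as well. So $J$ is independent. Finally, consider a vertex outside $J$ with label $z$. It violates (C1) with the member of $J$ labeled $z$ if $z\notin Y$, and with a member of $J$ vanishing at $z$ if $z\in Y$. So $J$ is an MIS.
\end{proof}

\section{Proof of Theorem~\ref{thm-three}}\label{sec-three}

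We first outline the argument. The graph $Q$ will consist of a bipartite graph and a large independent set of sites. We want every small set $T$ to be dominated by an independent set, while no independent set dominates nearly all of the sites.

The tree selector achieves this for random $T$, but the exponent in its failure probability is too small, by a polylogarithmic factor, for a union bound over all $T$. We therefore divide the vertices into blocks and superimpose many randomly relabeled copies on them, so that we can decide which copies to use after seeing $T$. A few blocks are left untreated, and we dominate them outright with another selector whose sites are the blocks. After two rounds there are so few blocks that the cube selector can do this.

\begin{definition}
A \textit{system} of width $w$ on a set $X$ of sites consists of a bipartite graph $E$ with sides $E^0,E^1$, a set $K(u)\subseteq X$ for each vertex $u$, and a partition of $V(E)$ into $w$ \textit{layers}. Its \textit{pieces} are $X$ and the $2w$ intersections of a layer with a side. A set $J\subseteq V(E)$ \textit{erases} a site $x$ if $x\in K(u)\cap K(u')$ for some $u,u'\in J$ in the same layer and on opposite sides. We require:
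\begin{enumerate}
\item[(S1)] every piece has between $|X|$ and $24|X|$ elements;
\item[(S2)] an independent set contained in one layer erases at most $|X|/100$ sites.
\end{enumerate}
A \textit{solution} for $T\subseteq V(E)\cup X$ is an independent set that meets both sides, dominates $T\cap V(E)$, and erases every site in $T\cap X$. The system is \textit{$(\epsilon,\mu)$-robust} if every $\epsilon$-spread random set has a solution with probability at least $1-e^{-\mu}$.
\end{definition}

The \textit{double} of a selector $F$ is the bipartite graph on $V(F)\times\{0,1\}$ in which $(u,0)$ and $(v,1)$ are adjacent when $u$ and $v$ are adjacent in $F$. If $J$ is an MIS of $F$, then $J\times\{0,1\}$ is an MIS of the double. For a set $T$, let $T_F$ be the set of $v\in V(F)$ with $(v,0)\in T$ or $(v,1)\in T$. If $T$ is $\epsilon$-spread, then $T_F$ is $2\epsilon$-spread.

\begin{lemma}\label{lem-compose}
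Let $\cS$ be an $(\epsilon,\mu)$-robust system of width $w$ on $g$ sites. Let $d\ge2$ be even, and suppose
\[
\gamma\mu\ge16\qquad\text{and}\qquad\gamma\mu e^{d/8}\ge2000wg .
\]
Put $t=(4d)^d$ and $N=gt$. Let $F$ be a selector on $17t$ sites with $N\le|V(F)|\le24N$. Then there is a system of width $8w+1$ on $N$ sites, containing the double of $F$, in which $T$ has a solution whenever $|T|\le\gamma\epsilon N$ and $F$ handles $T_F$.
\end{lemma}

\begin{proof}
Let $\cD\subseteq\{-1,1\}^d$ be a maximal set with $|\langle j,j'\rangle|\le d/2$ for all distinct $j,j'\in\cD$. By Hoeffding's inequality, each vector excludes at most a $2e^{-d/8}$ proportion of $\{-1,1\}^d$. So $D=|\cD|\ge e^{d/8}/2$.

Let $\Gamma=\Z_{4d}^d$, a group of order $t$. Split $\Z_{4d}$ into eight consecutive intervals of length $d/2$, indexed in order by $\Z_8$. For $j\in\cD$ and $y\in\Gamma$, let $\col_j(y)$ be the index of the interval containing $\langle y,j\rangle$. Then
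\begin{align}
\col_j(y+2j)&=\col_j(y)+4,\label{eq-col1}\\
\col_j(y+j_1+j_2-2j)&\ne\col_j(y)\qquad\text{for }j_1,j_2\in\cD\text{ not both equal to }j.\label{eq-col2}
\end{align}
The second relation holds because $\langle j_1+j_2-2j,j\rangle\in[-3d,-d/2]$.

\textit{The construction.} For each $y\in\Gamma$, take a copy $X_y$ of the site set of $\cS$. For each $a\in\Z_8$, $y\in\Gamma$, and $b\in\{0,1\}$, take a copy $U^b_{a,y}$ of the side $E^b$ of $\cS$, divided into pieces in the same way. These $17t$ sets are the \textit{blocks}, and we identify them with the sites of $F$.

The new site set is $\bigcup_yX_y$. Side $b$ consists of the blocks $U^b_{a,y}$ and $V(F)\times\{b\}$. For each $a$ and each layer of $\cS$, the copies of that layer in the blocks with index $a$ form one new layer. The double of $F$ is the last layer. Edges and sets $K$ are as follows.
\begin{enumerate}
\item[(E1)] For each triple $(a,y,j)\in\Z_8\times\Gamma\times\cD$, place a copy of $\cS$ on $U^0_{a,y-j}\cup U^1_{a,y+j}\cup X_y$. Each piece of $\cS$ is mapped to its copy by a uniformly random bijection, and all these bijections are independent. The set $K(u)$ is the union of the sets that $u$ receives in this way.
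\item[(E2)] Join all of $U^0_{a,z}$ to all of $U^1_{a,z+j+j'}$, for all distinct $j,j'\in\cD$.
\item[(E3)] Join all of $U^0_{a,z}$ to all of $U^1_{a',z}$ whenever $a'\ne a+4$.
\item[(E4)] Add the edges of the double of $F$. For $v\in V(F)$, the set $K(v)$ is a set of blocks. Join $(v,b)$ to every vertex of side $1-b$ in these blocks, and let $K(v,b)$ consist of all sites in these blocks.
\end{enumerate}

\textit{This is a system.} Condition (S1) is immediate. An independent set in the last layer erases sites in at most $17\delta t\le t/100$ blocks, since $F$ is a selector.

Let $J$ be an independent set in another layer, with index $a$, and suppose $J$ erases a site of $X_y$. Then $J$ meets some $U^0_{a,y-j}$ and some $U^1_{a,y+j'}$. By (E2), every such pair has $j=j'$. So only one of the copies in (E1) contributes to erasing sites of $X_y$, and $J$ erases at most $g/100$ of them. This proves (S2).

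\textit{Fixing the bijections.} Given $T$, call a block \textit{heavy} if $T$ has density greater than $\epsilon$ in one of its pieces. Say that $(a,y,j)$ \textit{fails} if none of its three blocks is heavy, but the part of $T$ in these blocks has no solution in that copy of $\cS$. By robustness, the $8tD$ triples fail independently, each with probability at most $e^{-\mu}$. So at least $\gamma tD$ of them fail with probability at most
\[
2^{8tD}e^{-\gamma\mu tD}\le e^{-\gamma\mu tD/2}\le e^{-500wgt}.
\]
The blocks have at most $17\cdot24wgt=408wgt$ elements in total. We can therefore fix the bijections so that, for every $T$, fewer than $\gamma tD$ triples fail.

\textit{Finding a solution.} Suppose $|T|\le\gamma\epsilon N$ and $F$ handles $T_F$ with witness $W$. Choose $j\in\cD$ that occurs in at most $\gamma t$ failing triples. For each $y\in\Gamma$, with $a=\col_j(y)$, form a \textit{group} of $17$ blocks. It consists of the three \textit{active} blocks
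\[
X_y,\qquad U^0_{a,y-j},\qquad U^1_{a,y+j},
\]
and the fourteen blocks $U^1_{a',y-j}$ and $U^0_{a',y+j}$ with $a'\ne a+4$. The groups partition the blocks. Indeed, by \eqref{eq-col1}, the block $U^0_{a',z}$ belongs to the group of $z+j$ if $a'=\col_j(z+j)$, and to the group of $z-j$ otherwise. Side $1$ is symmetric.

Discard a group if it contains a heavy block or a block of $W$, or if its triple $(\col_j(y),y,j)$ fails. There are at most $|T|/(\epsilon g)\le\gamma t$ heavy blocks, and $|W|\le17\gamma t$. So at most $19\gamma t$ groups are discarded. The set $Y$ of their blocks contains $W$ and has size at most $19\gamma\cdot17t$. Hence $F$ has an MIS $J_F$ disjoint from $T_F$ with $K(J_F)=Y$. For each remaining group, let $J_y$ be a solution for the part of $T$ in its active blocks. Put
\[
J=(J_F\times\{0,1\})\cup\bigcup_yJ_y .
\]

We check that $J$ is independent. The set $J_F\times\{0,1\}$ has no neighbors in blocks outside $Y$. Consider active blocks $U^0_{a,y-j}$ and $U^1_{a',y'+j}$. An edge of type (E3) between them would need $y=y'+2j$. But then $a'=a+4$ by \eqref{eq-col1}, so there is no such edge. An edge of type (E1) or (E2) needs $a=a'$ and $y'=y+j_1+j_2-2j$ for some $j_1,j_2\in\cD$. By \eqref{eq-col2}, this forces $j_1=j_2=j$ and $y=y'$. The edge then lies in the copy $(a,y,j)$, where $J_y$ is independent.

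The set $J_F\times\{0,1\}$ meets both sides and dominates the part of $T$ in the last layer. It also dominates all vertices and erases all sites in discarded groups. In a remaining group, $J_y$ deals with the part of $T$ in the active blocks. Since $J_y$ meets both sides, it dominates the other fourteen blocks by (E3). So $J$ is a solution for $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-three}]
For bounded $M$ we may take $M$ disjoint triangles, provided $\eta$ is small. So let $M$ be large. Let $d_1,d_2$ be the least even integers with
\[
e^{d_1/8}\ge(\log M)^9,\qquad e^{d_2/8}\ge(\log\log M)^{16},
\]
and put $t_i=(4d_i)^{d_i}$. Then $\log(17t_1)\le(\log\log M)^2$ and $t_2=o(\log M)$. Put
\[
g=\lfloor M/(2^{73}t_1t_2)\rfloor=M^{1-o(1)},\qquad N_1=gt_1,\qquad N_2=N_1t_2 .
\]

Let $\cS_0$ be the double of the selector $F$ from Lemma~\ref{lem-tree} with $m=N=g$, where $K(v,b)=K(v)$. This is a system of width $1$. If $F$ handles $T_F$ and $T$ contains at most $\gamma g$ sites, then adding these sites to $W$ yields a solution. By \eqref{eq-tail}, $\cS_0$ is $(\epsilon,g/\log^8M)$-robust for some constant $\epsilon>0$.

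Apply Lemma~\ref{lem-compose} to $\cS_0$ with $d=d_1$, using the selector from Lemma~\ref{lem-tree} with $m=17t_1$ and $N=N_1$. We obtain a system $\cS_1$ of width $9$ on $N_1$ sites. Let $\epsilon'>0$ be a small constant and let $T$ be $\epsilon'$-spread. By \eqref{eq-tail} and Lemma~\ref{lem-tree}, $T$ has no solution with probability at most
\[
\exp(-\gamma\epsilon N_1)+\exp\big(-N_1/(\log\log M)^{14}\big).
\]
So $\cS_1$ is $(\epsilon',N_1/(\log\log M)^{15})$-robust.

Now apply Lemma~\ref{lem-compose} to $\cS_1$ with $d=d_2$, using the selector from Lemma~\ref{lem-cube} with $m=17t_2$ and $N=N_2$. This is allowed because $mq^m=M^{o(1)}$. We obtain a system of width $73$ on a set $X$ of $N_2$ sites, in which \emph{every} set of at most $\eta'N_2$ elements has a solution, where $\eta'=\min\{\gamma\epsilon',\epsilon_1\}$.

Form $Q$ by adding the independent set $X\times\{0,1\}^{73}$ to the bipartite graph of this system. Join a vertex $u$ in layer $l$ and side $b$ to $(x,\omega)$ when $x\in K(u)$ and $\omega_l=b$. A set dominates all $2^{73}$ vertices $(x,\omega)$ if and only if it erases $x$.

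By (S2), an independent set erases at most $73N_2/100$ sites. An MIS contains some $(x,\omega)$ for each site $x$ that it does not erase, so $i(Q)\ge N_2/4$. Given at most $\eta'N_2$ vertices of $Q$, replace each $(x,\omega)$ among them by $x$ and take a solution. This solution dominates the given vertices, so $\tau(Q)>\eta'N_2$ by Observation~\ref{obs-dom}.

The two sides and $X\times\{0,1\}^{73}$ are independent sets of size at most $M$, and $N_2\ge M/2^{74}$. Enlarge each of them to size exactly $M$ using nonadjacent copies, as in Observation~\ref{obs-twins}.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

The lower bound on $n-\tau(n,k)$ follows from \eqref{eq-egt}. For the upper bound, we replace points of an affine plane by independent sets, and put a random blow-up of a graph $H$ on each line in $\ell$ directions. A free set must miss a substantial part of $H$ on every line, and this will force it to be small. Some MIS's do not lie on a single line. To make these large as well, we arrange that they involve few points, and we take $H$ to be a union of many copies of $Q$, most of which any few points leave undisturbed.

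Let $p$ be a sufficiently large prime, and put
\[
h=\lceil\log p\rceil,\qquad P=8h,\qquad\ell=\lceil36P^2h/\eta\rceil .
\]
All estimates below are for $p\to\infty$ and are uniform in $k$. Fix $\ell$ parallel classes in $\mathbb F_p^2$. From now on, a \textit{line} is one of their $\ell p$ lines. Two distinct points are \textit{linked} if some line contains both.

\begin{lemma}\label{lem-plane}
There is a set $\Pi\subseteq\mathbb F_p^2$ such that
\begin{enumerate}
\item[(a)] every line contains between $p/(2\ell^2)$ and $2p/\ell^2$ points of $\Pi$;
\item[(b)] a point outside a line $L$ is linked to at most $h+1$ points of $\Pi\cap L$;
\item[(c)] a pairwise linked subset of $\Pi$ that lies in no line has at most $2h+1$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep each point independently with probability $\ell^{-2}$. Then (a) holds whp by the Chernoff bound. Given linked points $z,z'$, at most $\ell^2$ points outside their line are linked to both. The probability that at least $h$ of these are kept is at most $1/h!=o(p^{-4})$. So we may assume that at most $h$ are kept, for every linked pair.

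For (b), let $z\notin L$ be linked to $z'\in\Pi\cap L$. Any other point of $L$ linked to $z$ is linked to both $z$ and $z'$, and lies outside their line. For (c), let $L$ be the line through two points of the set. At most $h$ points of the set lie outside $L$, and by (b) at most $h+1$ lie on $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $Q$ be given by Theorem~\ref{thm-three} with $M=k$. Let $H$ be the disjoint union of copies $Q_1,\dots,Q_P$ of $Q$, where $Q_r$ has parts $V_{r,1},V_{r,2},V_{r,3}$. A \textit{type} is a pair $(r,a)\in[P]\times[3]$. Each type gives an independent set of size $Pk$ in $H$, namely
\[
I_{r,a}=V_{r,a}\cup\bigcup_{r'\ne r}V_{r',1}.
\]

For each $z\in\Pi$, take a set $C_z$ of $Pk$ vertices, called a \textit{cell}. For a line $L$, let $V_L$ be the union of the cells on $L$. Define $\pi_L:V_L\to V(H)$ as follows. For each $z\in\Pi\cap L$, choose a uniformly random type $\theta(z,L)$, and let $\pi_L$ map $C_z$ onto $I_{\theta(z,L)}$ by a uniformly random bijection. These choices are independent for different pairs $(z,L)$.

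The graph $G$ on the union of the cells has the following edges. Cells of unlinked points are completely joined. Two distinct vertices of $V_L$ are adjacent when their images under $\pi_L$ are equal or adjacent in $H$. This is consistent: two distinct cells share at most one line, and every line makes each of its cells independent.

\begin{claim}
Whp, $i(G)\ge k$.
\end{claim}

By Lemma~\ref{lem-plane}(a), whp every type occurs on every line, so every $\pi_L$ is onto. Then $G[V_L]$ is obtained from $H$ by replacing vertices with nonempty cliques. Let $J$ be an MIS of $G$. If $J$ lies in some $V_L$, then $|J|\ge i(H)\ge P\eta k\ge k$.

Otherwise $J$ meets at most $2h+1$ cells, by Lemma~\ref{lem-plane}(c). Fix one of them, $C_z$. Let $C_{z'}$ be another, let $L$ be their line, and write $\theta(z,L)=(r,a)$ and $\theta(z',L)=(r',a')$. All but at most $2k$ vertices $u\in C_z$ have $\pi_L(u)$ outside $Q_r\cup Q_{r'}$. In any other copy $Q_{r''}$, both cells occupy just the independent set $V_{r'',1}$. So the only neighbor of such a vertex $u$ in $C_{z'}$ is the vertex with the same image.

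At least $Pk-4hk=Pk/2$ vertices of $C_z$ have this property for all the other cells meeting $J$. Each of them lies in $J$ or has a neighbor in $J$, and no vertex of $J$ accounts for two of them. Hence $|J|\ge Pk/2\ge k$.\hfill$\blacksquare$

\begin{claim}\label{claim-miss}
Let $S$ be free in $G$. For every line $L$, there are a type $\theta_L$ and a set $Z_L\subseteq V_{\theta_L}$ with $|Z_L|\ge\eta k/3$ and $\pi_L(S\cap V_L)\cap Z_L=\emptyset$.
\end{claim}

If this fails for $L$, then $\pi_L(S\cap V_L)$ misses fewer than $\eta k$ vertices of each $Q_r$. These vertices, together with one vertex of $V_{r,1}$, are too few to be a transversal of $Q_r$. So $\pi_L(S\cap V_L)$ contains an MIS $J_r\ne V_{r,1}$ of $Q_r$. By maximality, $J_r\not\subseteq V_{r,1}$.

Choose one preimage in $S$ of each vertex of $\bigcup_rJ_r$. This gives an MIS $J$ of $G[V_L]$. For each $r$, it meets a cell whose type on $L$ has first coordinate $r$. So $J$ meets at least $P>h+1$ cells. By Lemma~\ref{lem-plane}(b), each cell outside $L$ is completely joined to one of them. Thus $J\subseteq S$ is an MIS of $G$, a contradiction.\hfill$\blacksquare$

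\begin{claim}
Whp, every free set has size $O(pkP^2\log P)$.
\end{claim}

We first reveal the types $\theta(z,L)$. Given a choice of one type $\theta_L$ for each line, call $z\in\Pi$ \textit{poor} if $\theta(z,L)=\theta_L$ for fewer than $\ell/(6P)$ of the lines through $z$. This is half the expected number. So points are poor independently, each with probability at most $e^{-\ell/(24P)}$. Put $b=\lceil50pP\log(3P)\rceil$. Since $p^2\le e^{\ell/(48P)}$, the probability that some choice $(\theta_L)$ has at least $b$ poor points is at most
\[
(3P)^{\ell p}\,p^{2b}\,e^{-b\ell/(24P)}\le\exp\left(\ell p\log(3P)-\frac{b\ell}{48P}\right)=o(1).
\]

Next we reveal the bijections. Put $s=\lceil40pP^2(k+\log(3P))/\eta\rceil$. Fix types $\theta_L$ and sets $Z_L\subseteq V_{\theta_L}$ of size at least $\eta k/3$. Fix also a set $S'$ of $s$ vertices in cells of points that are not poor. If $\theta(z,L)=\theta_L$, then $\pi_L(S'\cap C_z)$ misses $Z_L$ with probability at most $(1-\eta/(3P))^{|S'\cap C_z|}$. By independence,
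\[
\pr\big[\pi_L(S'\cap V_L)\cap Z_L=\emptyset\text{ for all }L\big]\le\exp\left(-\frac{s\eta\ell}{18P^2}\right).
\]
There are at most $(ep^2Pk/s)^s\le p^s\le\exp(s\eta\ell/(36P^2))$ choices of $S'$, and at most $(3P2^k)^{\ell p}$ choices of the pairs $(\theta_L,Z_L)$. So the probability that the displayed event occurs for some choice is at most
\[
\exp\left(\ell p\,(k+\log(3P))-\frac{s\eta\ell}{36P^2}\right)=o(1).
\]
By Claim~\ref{claim-miss}, whp every free set has at most $bPk+s=O(pkP^2\log P)$ vertices.\hfill$\blacksquare$

\medskip
Fix $G$ satisfying the claims. By Lemma~\ref{lem-plane}(a), it has
\[
n_0=\Theta(p^2Pk/\ell^2)=\Theta(p^2k/\log^5p)
\]
vertices. Put $R=n/k$. We may assume that $R$ exceeds a large constant, since otherwise the claimed upper bound exceeds $n$ for large $C$. By Bertrand's postulate, we can choose $p=\Theta(\sqrt R\log^{5/2}R)$ with $n_0\le n=O(n_0)$. Replace vertices by cliques of bounded size to reach exactly $n$ vertices. By Observation~\ref{obs-twins}, every MIS still has size at least $k$, and every free set has size
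\[
O(pk\log^2p\,\log\log p)=O\big(\sqrt{kn}\,\log^5R\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
Part (b) is Theorem~\ref{thm-main} with $k=\lceil cn\rceil$. Taking $c$ to be a small constant times $\epsilon^2/\log^{10}(1/\epsilon)$ gives the lower bound in (a). If $i(G)\ge k$ and $\tau(G)\ge(1-\epsilon)n$, then \eqref{eq-egt} gives $k\le\epsilon^2n+\epsilon+1$. This proves the upper bound in (a).
\end{proof}

\section{Very large maximal independent sets}\label{sec-large}

Here the tree graph alone suffices.

\begin{proof}[Proof of Theorem~\ref{thm-large}]
Put $d=n-k$, and suppose $i(G)\ge k$. Every vertex lies in an MIS, so it has degree at most $d$. An MIS $I$ therefore meets at most $d^2$ edges, and some vertex of $I$ has degree at most $d^2/k$. This vertex and its neighbors form a transversal, which proves the upper bound.

For the lower bound we may assume that $n$ is large and $d>\sqrt n$, since $\tau(n,k)\ge1$. Put $r=\lceil2\log_2(2n)\rceil$. Let $L$ be the largest integer with $(r+1)(L+1)2^L\le d/2$, so that $m=2^L=\Omega(d/\log^2n)$. Put $\sigma=d/(4n(L+1))$. Take the tree graph $F$ with $s_i=2^i$ and $\lambda_i=\lfloor\sigma m_i\rfloor$. It has at most $d/2$ vertices. By Appendix Fact~\ref{fact-hall}(ii), we may assume that level $i$ serves $\sigma m_i/4$.

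Form $G$ by adding $n-|V(F)|$ pairwise nonadjacent vertices. Assign these to sites, at most $2n/m$ to each, and join a vertex assigned to $x$ to every $u$ with $x\in K(u)$. By Lemma~\ref{lem-treegraph}(a) with $A=B$, an independent set of $F$ dominates at most $(L+1)\sigma m\cdot2n/m=d/2$ new vertices. Hence $i(G)\ge k$.

Let $|T|\le\sigma m/8$. Then $T$ blocks at most $|T|/2^i\le\sigma m_i/8$ nodes of level $i$. So Lemma~\ref{lem-treegraph}(b) applies, with $Y$ consisting of $W$ and the sites of the new vertices in $T$. It gives an independent set dominating $T$. Therefore $\tau(G)>\sigma m/8=\Omega(d^2/(n\log^3n))$.
\end{proof}

\section{Questions}\label{sec-questions}

\subsection{The logarithmic factors}
Our bounds do not determine the exact order of $n-\tau(n,k)$, and we have not tried to optimize the exponent $5$. The case $k=2$ suggests a candidate.

\begin{question}
Is $n-\tau(n,k)=\Theta\big(\sqrt{kn\log(2n/k)}\big)$ for all $2\le k\le n$?
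\end{question}

\begin{question}
Is $\tau(n,k)=\Theta(1+(n-k)^2/n)$ for all $k\ge n/2$?
\end{question}

\subsection{Bipartite graphs}
The third color in Theorem~\ref{thm-three} is needed because sites have neighbors on both sides of a system. We do not see how to avoid it.

\begin{question}
Does Conjecture~\ref{conj-bet} hold for bipartite graphs?
\end{question}

\appendix
\section{Appendix}

The first fact is the usual random construction of a concentrator, which goes back to Pinsker \cite{Pinsker}.

\begin{fact}\label{fact-hall}
Let $1\le\lambda\le m$. In each of the following cases, $m$ nodes can be given lists of $r$ labels from $[\lambda]$ so that any set of at most $a$ nodes has distinct representatives:
\begin{enumerate}
\item[(i)] $r=3$ and $a=\lambda^2/(20m)$;
\item[(ii)] $r\ge2\log_2(2m)$ and $a=\lambda/2$.
\end{enumerate}
\end{fact}

\begin{proof}
Choose all labels independently and uniformly. Hall's condition fails for some set of $b\le a$ nodes with probability at most $\binom mb\binom\lambda b(b/\lambda)^{rb}$. In case (i) this is at most $(e^2mb/\lambda^2)^b\le(e^2/20)^b$. In case (ii) it is at most $(m^22^{-r})^b\le4^{-b}$. In both cases the sum over $b\ge1$ is less than $1$.
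\end{proof}

The second fact rests on the standard principle that a function smoothed by noise has bounded total influence; compare \cite[Chapter~2]{ODonnell}. What matters is that the bound does not depend on $m$.

\begin{fact}\label{fact-fourier}
Let $q\ge2$, and let $S\subseteq\Z_q^m$ have density $\sigma$. Let $a$ be uniformly random, and define $B_0(a),\dots,B_m(a)$ as in the proof of Lemma~\ref{lem-cube}. Then $S$ contains one of these sets with probability at most $3q^3\sigma$.
\end{fact}

\begin{proof}
Let $f$ be the indicator function of $S$. Let $g(a)$ be the average of $f(a+v)$ over $v\in\{0,1\}^m$, and let $g_x(a)$ be the average over those $v$ with $v_x=0$. Then $g(a)=(g_x(a)+g_x(a+e_x))/2$, where $e_x$ is the $x$-th unit vector. By Markov's inequality, $\pr[g(a)\ge1/2]\le2\sigma$. This covers the event $B_0(a)\subseteq S$.

Let $V_x(a)$ be the variance of $g_x$ on the set $a+\Z_qe_x$. If $g(a)<1/2$ and $B_x(a)\subseteq S$, then $g_x$ takes both the value $1$ and a value below $1/2$ on this set. So $V_x(a)\ge1/(8q)$. By Parseval's identity,
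\[
\E[V_x(a)]=\sum_{\xi:\,\xi_x\ne0}|\widehat f(\xi)|^2\prod_{x'\ne x}\cos^2(\pi\xi_{x'}/q),
\qquad\sum_\xi|\widehat f(\xi)|^2=\sigma .
\]
Put $\rho=\cos^2(\pi/q)$. When we sum over $x$, a vector $\xi$ with $t\ge1$ nonzero coordinates receives total weight at most
\[
t\rho^{t-1}\le\frac1{1-\rho}=\frac1{\sin^2(\pi/q)}\le\frac{q^2}4 .
\]
Thus $\sum_x\E[V_x(a)]\le q^2\sigma/4$. By Markov's inequality, some $V_x(a)$ is at least $1/(8q)$ with probability at most $2q^3\sigma$. Adding the two bounds proves the fact.
\end{proof}

\end{document}
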